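\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\bT}{\mathbf T}
\newcommand{\bW}{\mathbf W}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\co}{\mathcal O}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gr}{\mathfrak r}
\newcommand{\gs}{\mathfrak s}
\newcommand{\gp}{\mathfrak P}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ch}{\mathrm{char}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\unr}{\mathrm{unr}}
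\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\alg}{\mathrm{alg}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypothesis}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Anticyclotomic Main Conjectures and Trivial Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with good ordinary or multiplicative reduction
at $p>3$. Howard showed that a bipartite Euler system bounds the Selmer group of
$E$ over the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $K$.
We replace his bound by an exact formula, for either sign and for $p$ split or
inert in $K$. No Euler system or nonvanishing criterion is assumed. For good $p$
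we need only his hypotheses on $E$ and $K$; for multiplicative $p$ we also ask
that $E[p]$ ramify at a second multiplicative prime. The bound is an equality
unless $E$ is split multiplicative at the primes of $K$ above $p$. In that case
it can be strict, and we determine the missing factor.
\end{abstract}

\maketitle

\section{Introduction}

Fix an elliptic curve $E/\Q$ of conductor $N$, a prime $p>3$ of good ordinary or
multiplicative reduction, and an imaginary quadratic field $K$ whose discriminant
$d_K$ is prime to $pN$. Write $\epsilon$ for the character of $K$, and factor
$N=N^+N^-$, where $N^-$ collects the primes other than $p$ which are inert in
$K$. We suppose throughout that $E[p]$ is irreducible and $N^-$ is squarefree.
Let $D_\infty/K$ be the anticyclotomic $\Z_p$-extension and $\Lambda$ its Iwasawa
algebra. Let $X$ be the Pontryagin dual of $\Sel_{p^\infty}(E/D_\infty)$, and
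$\cS$ the compact $\Lambda$-adic Selmer group. In the definite case,
$\epsilon(N^-)=-1$, Gross points give an element $\lambda^\infty\in\Lambda$, and we
put $\cI=\lambda^\infty\Lambda$. In the indefinite case, Heegner points give a
class $\kappa^\infty\in\cS$, and we put $\cI=\ch(\cS/\Lambda\kappa^\infty)$.

Howard \cite[Theorem 3.2.3]{How} proved that if $\lambda^\infty$ or $\kappa^\infty$
is nonzero and belongs to a bipartite Euler system, then $\ch(X_\tors)$ divides
$\cI^2$. He also showed that equality would follow from a nonvanishing property
of the rest of the system. For good $p$, this equality is the main conjecture of
Bertolini--Darmon and Perrin-Riou.

Many cases have since been settled. For good $p$, Burungale--Castella--Kim
\cite{BCK} and Bertolini--Longo--Venerucci \cite{BLV} obtain equality when $p$ is
not anomalous, the representation $E[p]$ is surjective, and $E[p]$ satisfies
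ramification conditions at the primes dividing $N$; see \cite{LPV} for modular
forms. Sweeting \cite{Swe} and Burungale--Castella--Skinner \cite{BCS} remove the
ramification conditions when $p$ splits in $K$, the latter for $N^-=1$. For
multiplicative $p$, the results in this direction known to us, such as
\cite{SU,SZ,Cas}, assume that $p$ splits in $K$.

The purpose of this article is to compute the ratio of the two ideals. Our main
result, Theorem \ref{main}, is the formula
$$
\cI^2=\mathcal E\cdot\ch(X_\tors),
$$
with $\mathcal E$ as follows. Let $\gamma$ generate $\Gal(D_\infty/K)$, let $D_t$ be
the decomposition field of a prime above $p$, of degree $p^t$ over $K$, and put
$\omega=\gamma^{p^t}-1$. Then
$$
\mathcal E=\begin{cases}
1&\text{if }p\nmid N,\text{ or if }p\mid N\text{ splits in }K\text{ and }a_p(E)=-1,\\
\omega^2&\text{if }p\mid N\text{ splits in }K\text{ and }a_p(E)=1,\\
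\omega&\text{if }p\mid N\text{ is inert in }K\text{ and }\epsilon(N^-)=-1,\\
\ch(U)&\text{if }p\mid N\text{ is inert in }K\text{ and }\epsilon(N^-)=1,
\end{cases}
$$
where $U$, the module of universal norms, is the image of $\cS$ in
$H^1(D_t,T_pE)$. If $p\nmid N$ there is no further hypothesis: $p$ may be inert
or anomalous, it may divide Tamagawa numbers, and $E$ may have complex
multiplication. If $p\mid N$ we assume that $E[p]$ is ramified at some
multiplicative prime other than $p$. In the second and third lines Howard's
inequality is strict at the augmentation ideal, so no verification of his
criterion could have treated these cases.

The proof has three parts. First we weaken the notion of Euler system, indexing
it by \emph{ordered} sequences of admissible primes and asking for a reciprocity
law only at the last prime. The construction of Bertolini and Darmon \cite{BD05}
yields such a system without any multiplicity one hypothesis. The weaker axioms
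still force the defect in the main conjecture to be the square of a single
element of $\Lambda$, which is the same at every level. Second, we divide this
element by its trivial zero and express the value of the quotient at the trivial
character through a Selmer complex at a well chosen level. At an inert
multiplicative prime the level is indefinite, and the role of the $L$-value is
played by the valuation at $p$ of a Heegner class. Third, we approximate the
chosen level by a newform in characteristic zero, and use the cyclotomic main
conjecture \cite{BCS,Kato,Ski} to see that the value is a unit.

Raising the level until a known special value formula applies is the strategy of
W.~Zhang \cite{Zha}, and of \cite{BCK,BLV}. Our use of ultraproducts and of lifts
modulo high powers of $p$ follows Sweeting \cite{Swe}, whose work is the closest
to ours in method. Other borrowings are indicated where they occur.

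We have not removed the ramification hypothesis for $p\mid N$. It is used only to
quote the cyclotomic main conjecture from \cite{Ski} and Ihara's lemma from
\cite{MS}. Like \cite{How}, we say nothing about reducible $E[p]$ or about $N^-$
with square factors.

\section{Euler systems along chains}

This section concerns Galois cohomology only. The Euler system to which it will
be applied is constructed in \S\ref{construction}.

\subsection{Local conditions}

Let $E$, $p$, $K$ be as in the introduction, and let $N'$ be the prime-to-$p$ part
of $N$.

\begin{Hyp}\label{hyp}
Throughout the article we assume that
\begin{enumerate}
\item $E[p]$ is an irreducible $G_\Q$-module,
\item $N^-$ is squarefree.
\end{enumerate}
\end{Hyp}

As $(d_K,pN)=1$, the field $K$ is not contained in $\Q(E[p^\infty])$, and (a) is
equivalent to absolute irreducibility over $G_K$. Put $T=T_pE$,
$V=T\otimes\Q_p$ and $W=E[p^\infty]$. Let $T^+\subset T$ be the ordinary line at
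$p$, and $\alpha$ the eigenvalue of Frobenius on $T^-=T/T^+$.

Put $\Gamma=\Gal(D_\infty/K)$, identified with $\Z_p$ by $\gamma$, and let $\iota$
be the involution of $\Lambda$ inverting $\Gamma$. We write the expansion of
$a\in\Lambda$ as $a(\one)+a'(\one)(\gamma-1)+\cdots$, and set
$\gp_0=(\gamma-1)$. The symbol $\sim$ means equality up to a unit, and we do not
distinguish a principal ideal from a generator. Let $\bT=T\otimes\Lambda$ and let
$\bW$ be its Cartier dual, so that $H^1(K,\bT)=\varprojlim H^1(D_m,T)$ and
$H^1(K,\bW)=H^1(D_\infty,W)$. Pontryagin duals $(\ )^\vee$ carry the
contragredient action of $\Gamma$.

For $v\mid N'$ put $L_v=H^1(K_v,\bT)$. This is a torsion module not supported at
$\gp_0$, as $H^1(K_v,T)$ is finite. For $v\mid p$ let $L_v$ be the image of the
injection $H^1(K_v,\bT^+)\to H^1(K_v,\bT)$. Among the classes unramified outside
$Np$, the $L_v$ cut out $\cS$, and their annihilators in $H^1(K_v,\bW)$ cut out
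$X^\vee$. These are the modules of \cite[\S3.1]{How}.

We distinguish three cases:
\begin{itemize}
\item[(N)] $p\nmid N$, or $p\mid N$ splits in $K$ and $\alpha=-1$;
\item[(S)] $p\mid N$ splits in $K$ and $\alpha=1$;
\item[(I)] $p\mid N$ is inert in $K$.
\end{itemize}
The number $e$ of primes $v\mid p$ at which $E$ is split multiplicative is $0$,
$2$ and $1$, respectively. In case (N) put $\omega=1$. Otherwise let $\omega$ be as
in the introduction, and let $\bq\in\Q_p^\times$ be the Tate period. It is the
class of the extension $T$ in $H^1(K_v,\Z_p(1))=K_v^\times\hat\otimes\Z_p$. Write
$\rec_v:K_v^\times\hat\otimes\Z_p\to\Gamma=\Z_p$ for the reciprocity map. Finally,
let $L_v'$ be the saturation of $L_v$ in the $\Lambda$-module $H^1(K_v,\bT)$.

\begin{Lem}\label{saturation}
In cases {\rm (N)} and {\rm (S)} we have $L'_v=L_v$, and in case {\rm (S)} also
$\rec_v(\bq)\ne0$. In case {\rm (I)} we have $L'_p/L_p\cong\Lambda/\omega$.
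\end{Lem}

\begin{proof}
For $v\mid p$ the quotient $H^1(K_v,\bT)/L_v$ is the kernel of
$$\partial:H^1(K_v,\bT^-)\to H^2(K_v,\bT^+).$$
For $0\neq a\in\Lambda$, the $a$-torsion of the source is $H^0(K_v,\bT^-/a)$. In
case (N), the character of $G_{K_v}$ on $\bT^-$ is nontrivial modulo every height
one prime, because inertia has open image in $\Gamma$ and Frobenius does not act
on $T^-$ by a $p$-power root of unity. So there is no torsion.

In the other cases the torsion is $\Lambda/\omega$, generated by the cocycle
$\sigma\mapsto([\sigma]-1)/\omega$. Modulo $\omega$ this cocycle is the
homomorphism $G_{K_v}\to\Gamma^{p^t}\cong\Z_p$. The target of $\partial$ is
$\Lambda/\omega$, and $\partial$ is cup product with $\bq$. Hence $\partial$ acts on
the torsion by $\pm p^{-t}\rec_v(\bq)$. If $p$ is inert, $\rec_v$ kills
$\Q_p^\times$. If $p$ splits, $\rec_v$ is nontrivial on units and kills
$\varpi/\bar\varpi$, where $\varpi$ generates a power of $v$. If it killed $\bq$,
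then $\bq$ would be algebraic, contrary to \cite{BDGP}.
\end{proof}

A prime $\ell\nmid Np$ is \emph{$j$-admissible} if it is inert in $K$,
$\ell^2\not\equiv1\pmod p$, and $a_\ell(E)\equiv b_\ell(\ell+1)\pmod{p^j}$ for a sign
$b_\ell$. Then $E[p^j]\cong\Z/p^j\oplus\mu_{p^j}$ over $K_\ell$, and accordingly
$$H^1(K_\ell,\bT/p^j)=H^1_\unr\oplus H^1_\ord.$$
Each summand is free of rank one over $\Lambda/p^j$ and is its own orthogonal
complement \cite[Lemmas 2.2.1, 3.1.2]{How}. Put $F=K(E[p^\infty])$. The next lemma
extends \cite[Theorem 3.2]{BD05}.

\begin{Lem}\label{cheb}
For $0\ne c\in H^1(K,E[p])$ and any $j$, infinitely many $j$-admissible primes
$\ell$ satisfy $\loc_\ell(c)\neq0$.
\end{Lem}

\begin{proof}
Inertia at $p$ contains an element with eigenvalues $\zeta,1$ on $T$, where
$\zeta$ has order $p-1\ge4$. By Dickson's classification, either the image of
Galois on $E[p]$ contains $\mathrm{SL}_2(\F_p)$, or its projective image contains a
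Klein four-group. In the second case $-1$ is the commutator of lifts of two
generators. So the image contains $-1$ modulo $p$, and a limit of $p$-power
powers shows that the image on $T$ contains $-1$.

Localization at an inert prime commutes with $\Gal(K/\Q)$, so we may suppose
$c\in H^1(\Q,B)$, with $B=E[p]$ or $E[p]\otimes\epsilon$. A central element of
$\Gal(F/\Q)$ acts on $B$ by $-1$, so $c|_{G_F}\ne0$, and $c(G_F)=B$ by
irreducibility. Choose $\sigma\in G_\Q$ of pro-order prime to $p$, nontrivial on
$K$, with eigenvalues $\pm(\zeta,1)$ on $T$, the sign being such that
$(\sigma-1)B\neq B$. Then $c(\sigma)\in(\sigma-1)B$. Take $h\in G_F$ with
$c(h)\notin(\sigma-1)B$. Any prime with Frobenius sufficiently close to $h\sigma$
will do.
\end{proof}

\subsection{Patched Selmer modules}\label{patching}

We use the formalism of \cite[\S2]{Swe}. Fix a nonprincipal ultrafilter on the
positive integers. ``Almost all $j$'' refers to this ultrafilter, and limits of
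sequences in compact spaces are taken along it.

A \emph{$j$-chain} is a finite ordered sequence $n$ of distinct $j$-admissible
primes; we use the same letter for their product, and write $n\ell$ for the
result of appending $\ell$. It is \emph{definite} if $\epsilon(nN^-)=-1$, and
\emph{indefinite} otherwise. A \emph{chain} $\gn=(n_j)_j$ is a sequence of
$j$-chains of one fixed length. A chain of length one is an \emph{ultraprime}
$\gl=(\ell_j)$. If $\ell_j\nmid n_j$ for all $j$, we write $\gl\nmid\gn$ and may form
$\gn\gl$.

Let $B$ be a finite Galois module of $p$-power order unramified outside $Np$. The
groups $H^1(G_{K,Npn_j},B)$ of classes unramified outside $Npn_j$ have bounded
order. Let $H^1_\gn(K,B)$ be their ultraproduct, a finite group, and define
$H^1(K_\gl,B)$ in the same way. Extend these definitions to compact modules by
inverse limits and to discrete modules by direct limits. All these operations are
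exact, so long exact sequences, local duality and the global reciprocity law
persist. So does the exact Poitou--Tate sequence
$$
H^1_\gn(K,\bT)\to\bigoplus_{v\mid Np\gn}H^1(K_v,\bT)\to H^1_\gn(K,\bW)^\vee.
$$
These $\Lambda$-modules are finitely generated, by Nakayama's lemma. For a
submodule $L$ of the middle term, let $\cS(L)$ be its preimage and $X(L)$ the
quotient of the last term by its image. For $L_1\subset L_2$ we obtain an exact
sequence
\begin{equation}\label{PT}
0\to\cS(L_1)\to\cS(L_2)\to L_2/L_1\to X(L_1)\to X(L_2)\to0.
\end{equation}

Let $\cS_\gn$, $X_\gn$ be given by $L_v$ at $v\mid Np$ and by
$H^1_\ord\cong\Lambda$ at the ultraprimes of $\gn$. Define $\cS'_\gn$, $X'_\gn$
likewise with $L'_v$ in place of $L_v$. For the empty chain we drop the
subscript. The primed and unprimed modules agree except in case (I), where
\begin{equation}\label{prime}
0\to\cS_\gn\to\cS'_\gn\to\Lambda/\omega\to X_\gn\to X'_\gn\to0
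\end{equation}
is exact. For $\gl\nmid\gn$ these modules can also be computed from
$H^1_{\gn\gl}$, using the unramified condition at $\gl$. Let $x_\gl\in X_\gn$ be the
image of a generator of $H^1_\ord(K_\gl,\bT)$. Write $\langle\ ,\ \rangle_v$ for the
$\Lambda$-valued sesquilinear Tate pairing on $H^1(K_v,\bT)$.

\begin{Lem}\label{dual}
\begin{enumerate}
\item There are identifications
$$\cS'_\gn\cong\Hom_\Lambda(X'_\gn,\Lambda)=\Hom_\Lambda(X_\gn,\Lambda),$$
the first of which is $\iota$-linear. A class $c$ takes the image of
$y\in H^1(K_v,\bT)$ to $\langle y,\loc_vc\rangle_v$. In particular $\cS'_\gn$ is
free, of the same rank as $X_\gn$.
\item The elements $x_\gl$, for $\gl\nmid\gn$, generate $X_\gn$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $J_m=(p^m,\gamma^{p^m}-1)$. For a discrete $\Lambda$-module $H$, sending $c$ to
$x\mapsto\sum_{\sigma\in\Gal(D_m/K)}p^mx(\sigma c)\sigma$ identifies $H[J_m]$ with
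$\Hom_\Lambda(H^\vee,\Lambda/J_m)$. Since $E(K)[p]=0$, we have
$H^1_\gn(K,\bW)[J_m]=H^1_\gn(K,\bT/J_m)$. In the limit
$$\Hom_\Lambda(H^1_\gn(K,\bW)^\vee,\Lambda)\cong H^1_\gn(K,\bT),$$
with the stated formula. Thus $\Hom_\Lambda(X(L),\Lambda)$ consists of the classes
orthogonal to $L$. Over the fraction field of $\Lambda$ the local pairings are
perfect, and $L_v$ spans its own orthogonal complement. So the orthogonal
complement of both $L_v$ and $L_v'$ is $L'_v$. As reflexive $\Lambda$-modules are
free, this proves (a).

If (b) failed, some nonzero $c=(c_j)\in H^1_\gn(K,E[p])$ would vanish at every
$\gl\nmid\gn$. Applying Lemma \ref{cheb} to each nonzero $c_j$ gives a
contradiction.
\end{proof}

\subsection{The rigidity theorem}

\begin{Def}\label{es}
An \emph{Euler system} assigns to each $j$ and each $j$-chain $n$
\begin{itemize}
\item an element $\lambda_{n,j}\in\Lambda/p^j$ if $n$ is definite;
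\item a class $\kappa_{n,j}\in H^1(G_{K,Npn},\bT/p^j)$ if $n$ is indefinite, which is
ordinary at the primes of $n$ and comes from $H^1(K_v,\bT^+/p^j)$ for $v\mid p$.
\end{itemize}
For the empty chain these must be the reductions of a \emph{special element}
$\lambda^\infty\in\Lambda$ or $\kappa^\infty\in\cS$. For suitable identifications of
$H^1_\ord$ and $H^1_\unr$ with $\Lambda/p^j$, we require
\begin{enumerate}
\item $\loc_\ell(\kappa_{n\ell,j})=\lambda_{n,j}$ if $n$ is definite,
\item $\loc_\ell(\kappa_{n,j})=\lambda_{n\ell,j}$ if $n$ is indefinite.
\end{enumerate}
\end{Def}

A bipartite Euler system in the sense of \cite[\S3.2]{How} is an example. We ask
for no relation between different orderings of the same primes, and for no
compatibility in $j$ when $n$ is nonempty.

Fix an Euler system. Passing to the limit in $j$ gives $\lambda_\gn\in\Lambda$ or
$\kappa_\gn\in\cS_\gn$ for each chain, and these satisfy the same reciprocity laws
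over $\Lambda$. Put
$$
\cC_\gn=\ch(X'_{\gn,\tors}),\qquad
\cI'_\gn=\begin{cases}\lambda_\gn&\gn\text{ definite,}\\
\ch(\cS'_\gn/\Lambda\kappa_\gn)&\gn\text{ indefinite.}\end{cases}
$$

\begin{Prop}\label{edge}
\begin{enumerate}
\item If $\gn$ is definite then $\lambda_\gn$ kills $X_\gn$. If $\gn$ is indefinite
and $\kappa_\gn\neq0$ then $X_\gn$ has rank one.
\item Write $\{\gn,\gn\gl\}=\{\ga,\gb\}$ with $\ga$ definite, and suppose
$\lambda_\ga\ne0$. Identify the local condition of $\gb$ at $\gl$ with $\Lambda$, and
write $\loc_\gl(\cS'_\gb)=a\Lambda$. Then $a\sim a^\iota$,
$\cI'_\ga\sim a\,\cI'_\gb$ and $\cC_\ga\sim a^2\cC_\gb$.
\end{enumerate}
\end{Prop}

\begin{proof}
For definite $\gn$, the class $\kappa_{\gn\gl}$ and (\ref{PT}) show that
$\lambda_\gn x_\gl=0$, and Lemma \ref{dual}(b) applies. If $\kappa_\gn\ne0$, it is a
nonzero functional on $X_\gn$, so is nonzero on some $x_\gl$. Then
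$\lambda_{\gn\gl}\ne0$, so $X_{\gn\gl}$ is torsion. Its quotient
$X_\gn/\Lambda x_\gl$ is therefore torsion, which proves (a).

In (b), $\kappa_\gb\neq0$ by reciprocity. So $\cS'_\ga=0$ and
$\cS'_\gb\cong\Lambda$, and $\cI'_\ga\sim a\cI'_\gb$ is the reciprocity law. Let
$\cS^0$, $X^0$ be obtained from the primed modules by allowing all of
$H^1(K_\gl,\bT)$ at $\gl$. By (\ref{PT}) there are exact sequences
$$
0\to\cS^0\to\Lambda\to X'_\ga\to X^0\to0,\qquad
0\to\cS'_\gb\to\cS^0\to\Lambda\to X'_\gb\to X^0\to0.
$$
As $X^0$ is torsion, $\Lambda\to X'_\gb$ is injective and $\cS^0=\cS'_\gb$. The first
sequence gives $\cC_\ga\sim a\,\ch(X^0)$. A generator of $\cS'_\gb$ embeds
$X'_\gb/\tors$ in $\Lambda$ with finite cokernel, and by Lemma \ref{dual}(a) it takes
the image of $1\in\Lambda$ to a unit multiple of $a^\iota$. Hence
$\ch(X^0)\sim a^\iota\cC_\gb$. Finally, complex conjugation acts $\iota$-linearly
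on $X'_\ga$ and $X^0$, so $a\sim a^\iota$.
\end{proof}

Call a chain \emph{live} if the elements attached to all its initial segments,
including the empty one and itself, are nonzero.

\begin{Thm}\label{rigidity}
Suppose that the special element is nonzero, and let $\delta\in\Lambda$ be the
greatest common divisor of the $\lambda_\gn$ over all definite live chains. Then
$$(\cI'_\gn)^2\sim\delta^2\,\cC_\gn$$
for every live chain. For each height one prime $\gp$ there is a nonempty definite
live chain with $\cC_\gn\notin\gp$. In case {\rm (I)}, $\omega$ divides $\delta$.
\end{Thm}

\begin{proof}
By Proposition \ref{edge}, the ratio $(\cI'_\gn)^2/\cC_\gn$ is the same for all live
chains. Let $\gn$ be live. If it is indefinite, Lemma \ref{dual} provides $\gl$
such that a generator of $\cS'_\gn$ takes $x_\gl$ outside $\gp$. Then $\gn\gl$ is live
and $\ord_\gp\cC_{\gn\gl}=\ord_\gp\cC_\gn$. If $\gn$ is definite, every $\gn\gl$ is
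live, $\cC_{\gn\gl}$ divides $\cC_\gn$, and $a$ generates the annihilator of $x_\gl$
in $X'_\gn$. If moreover $\cC_\gn\in\gp$, we can choose $x_\gl$ nonzero in the
localization $X'_{\gn,\gp}$, and then $\ord_\gp\cC_{\gn\gl}<\ord_\gp\cC_\gn$.
Repeating these steps proves the second claim. It follows that the order of the
ratio at $\gp$ is $2\,\ord_\gp\delta$.

In case (I), for $\gn$ definite and live, (\ref{prime}) embeds $\Lambda/\omega$ in
$X_\gn$, which is killed by $\lambda_\gn$.
\end{proof}

\subsection{Reduction at the augmentation ideal}\label{complexes}

For a $j$-chain $n$ consider the Selmer complex \cite[Chapter 6]{Nek06} of
$\bT/J_j$ with the following local conditions. At $v\mid p$ use the cochains of
$\bT^+/J_j$. At $v\mid N'$ use all cochains. At $\ell\mid n$ use the subcomplex
consisting of the $0$-cochains and the $1$-cocycles with ordinary class.

This complex is perfect, has Euler characteristic zero, and commutes with base
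change; at $\ell$ this holds because the cohomology of the local condition is
free and commutes with base change. Modulo the maximal ideal its $H^0$ and $H^3$
vanish, as $E(K)[p]=0$. So it is represented by a square matrix, mapping degree
$1$ to degree $2$, of size bounded in terms of the length of $n$. For a chain
$\gn$, let $A_\gn$ be the limit of these matrices, $C_\gn$ the resulting complex
over $\Lambda$, and $\overline C_\gn=C_\gn/\gp_0C_\gn$. Over each finite quotient of
$\Lambda$, the cohomology of $C_\gn$ is the ultraproduct of the cohomology of the
original complexes.

For a finite module $B=\bW[J]$, let $\widetilde H(B)$ be the group of cocycles
unramified outside $Npn$ and ordinary at $n$, equipped with trivializations at
each $v\mid N'$ and with trivializations of their images in $B^-$ at each
$v\mid p$, modulo coboundaries. Patch and take limits as in \S\ref{patching}.
Duality for Selmer complexes \cite[\S6.3]{Nek06} gives
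\begin{equation}\label{H2}
H^2(C_\gn)^\vee=\widetilde H(\bW),\qquad H^2(\overline C_\gn)^\vee=\widetilde H(W).
\end{equation}
We have $H^1(C_\gn)=\cS_\gn$, and forgetting trivializations gives an exact sequence
\begin{equation}\label{XZ}
0\to X_\gn\to H^2(C_\gn)\to\bigoplus_{v\mid p}H^0(K_v,\bW^-)^\vee\oplus
\bigoplus_{v\mid N'}H^0(K_v,\bW)^\vee\to0.
\end{equation}
The first sum has characteristic ideal $\omega^e$; let $\cP$ be that of the
second. Put $P_v=\det(1-\Fr_v\mid V^{I_v})\neq0$, and for $q$ exactly dividing $N$
let $c_q$ be the valuation of the Tate period at $q$. A finitely decomposed $v$
contributes $\det(1-[\Fr_v]^{\pm1}\Fr_v\mid V^{I_v})$ to $\cP$
\cite[Proposition 2.4]{GV}. A prime $q\mid N^-$ splits completely in $D_\infty$, and
contributes $\#H^0(K_q,W)\sim c_q(q^2-1)$. Therefore
\begin{equation}\label{P}
\cP(\one)\sim\prod_{v\mid N'}P_v\prod_{q\mid N^-}c_q.
\end{equation}

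Both $H^1(\overline C_\gn)$ and $\widetilde H(T)$ contain
$Z=\bigoplus_{v\mid p}H^0(K_v,T^-)\cong\Z_p^e$, with quotient contained in the
torsion free module $H^1_\gn(K,T)$. Both have the same rank as
$H^2(\overline C_\gn)$, so both equal $Z$ if that rank is $e$. Let $h_\gn$ be the
order of $H^2(\overline C_\gn)_\tors$. The next lemma is the usual computation of
the height of a Tate period; compare \cite[Chapter 11]{Nek06}.

\begin{Lem}\label{bockstein}
If $H^2(\overline C_\gn)$ has rank $e$ then, up to a unit,
$$\det A_\gn\equiv h_\gn\prod_v\rec_v(\bq)\cdot(\gamma-1)^e\pmod{\gp_0^{e+1}},$$
the product being over the $e$ split multiplicative primes above $p$.
\end{Lem}

\begin{proof}
Put $A_\gn(\one)$ in Smith normal form. The coefficient in question is then $h_\gn$
times the determinant of the Bockstein map $Z\to H^2(\overline C_\gn)/\tors$. By
(\ref{XZ}), localization identifies the target with
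$\bigoplus_vH^2(K_v,T^+)=\Z_p^e$. The map
$C_\gn\to\bigoplus_v\mathrm R\Gamma(K_v,\bT^+)$ commutes with Bockstein maps, and
takes the basis vector of $Z$ at $v$ to $\pm\bq\in H^1(K_v,T^+)$. The local
Bockstein map is cup product with $G_{K_v}\to\Gamma$, which is $\pm\rec_v$.
\end{proof}

In case (I), a class $\kappa\in\cS_\gn$ localizes into $H^1(K_p,\bT^+)$. Let
$\ord(\kappa)\in\Z_p$ be the valuation of its image in
$H^1(K_p,T^+)=K_p^\times\hat\otimes\Z_p$. Define
\begin{equation}\label{theta}
\theta_\gn=\begin{cases}
\lambda_\gn(\one)&\text{in case (N), for $\gn$ definite,}\\
\lambda_\gn'(\one)/\rec_v(\bq)&\text{in case (S), for $\gn$ definite,}\\
\ord(\kappa_\gn)/c_p&\text{in case (I), for $\gn$ indefinite.}
\end{cases}
\end{equation}

\begin{Prop}\label{value}
Suppose that the special element is nonzero and that $\delta=\omega\delta_0$ with
$\delta_0\in\Lambda$. There is a nonempty chain $\gn$, of the parity indicated in
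{\rm(\ref{theta})}, such that $H^2(\overline C_\gn)$ has rank $e$ and
$$\delta_0(\one)^2\,h_\gn\sim\cP(\one)\,\theta_\gn^2.$$
\end{Prop}

\begin{proof}
Choose a nonempty definite live chain $\ga$ with $\cC_\ga\notin\gp_0$. In cases (N)
and (S) take $\gn=\ga$. By (\ref{XZ}), $\det A_\gn\sim\omega^2\cC_\gn\cP$, which
vanishes to order exactly $e$ at $\gp_0$. So the rank is $e$. By Theorem
\ref{rigidity}, $\delta_0^2\det A_\gn\sim\cP\lambda_\gn^2$. Now compare coefficients
of $(\gamma-1)^e$ using Lemma \ref{bockstein}, noting that
$\rec_{\bar v}(\bq)=-\rec_v(\bq)$.

In case (I), $X_{\ga,\gp_0}\ne0$ by (\ref{prime}). Choose $\gl$ with $x_\gl$ nonzero
in this module, and put $\gn=\ga\gl$. Then $\loc_\gl(\cS_\gn)\subset\gp_0$ by
(\ref{PT}). On the other hand, Proposition \ref{edge} shows that
$\loc_\gl(\cS'_\gn)\not\subset\gp_0$ and $\cC_\gn\notin\gp_0$. So (\ref{prime}) gives
$$\cS_\gn=\omega_1\cS'_\gn,\qquad\ch(X_{\gn,\tors})\sim\cC_\gn\,\omega/\omega_1$$
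for a divisor $\omega_1$ of $\omega$ lying in $\gp_0$.

The matrix $A_\gn$ has corank one. Let $y$ generate its kernel $\cS_\gn$, and let
$z$ generate $\Hom_\Lambda(H^2(C_\gn),\Lambda)$. The adjugate of $A_\gn$ is
$\beta\cdot y\otimes z$, where $\beta\sim\ch(H^2(C_\gn)_\tors)$. By (\ref{H2}) and the
proof of Lemma \ref{dual}, we may regard $z$ as a generator of
$$\widetilde H(\bT)=\ker\Big(\cS_\gn\to\bigoplus_{v\mid N'}L_v\Big),$$
and restriction of functionals to $X_\gn$ is the inclusion of this module in
$\cS'_\gn$. Thus $z=by$ with $b(\one)\ne0$, and the cokernel of
$X_\gn/\tors\to H^2(C_\gn)/\tors$ has characteristic ideal $(b\omega_1)^\iota$. Now
(\ref{XZ}) gives
$$\beta\sim\cC_\gn\,\cP\,(\omega/\omega_1)^2/b^\iota.$$
As $\omega$ is squarefree, $\beta(\one)\ne0$. The vectors $y$, $z$ are primitive, so
are nonzero modulo $\gp_0$. Hence $A_\gn(\one)$ has corank one.

The reductions of $y$ and $z$ therefore lie in
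$H^1(\overline C_\gn)=Z=\widetilde H(T)$, with coordinates $y_0$ and $b(\one)y_0$,
say. The entries of the adjugate of $A_\gn(\one)$ generate $h_\gn\Z_p$, so
$$h_\gn\sim\big(\cC_\gn\cP\,\omega^2/\omega_1^2\big)(\one)\cdot y_0^2.$$
Finally $\kappa_\gn\sim(\cI'_\gn/\omega_1)\,y$, and the coordinate of its reduction is
$\pm\theta_\gn$, because $1\in Z$ maps to $\pm\bq$. The claim follows from
$(\cI'_\gn)^2\sim\omega^2\delta_0^2\cC_\gn$.
\end{proof}

\section{Congruences between modular forms}

We now construct an Euler system and compare it with newforms in characteristic
zero. All newforms have weight two and trivial character. Fix embeddings of
$\Q^\alg$ into $\mathbf C$ and $\Q_p^\alg$, and let $f$ be the newform of $E$.

\subsection{Shimura curves}

\begin{Hyp}\label{ram}
From now on, if $p\mid N$ we assume that $E[p]$ is ramified at some prime $q\ne p$
exactly dividing $N$.
\end{Hyp}

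When $p\mid N$, the image of Galois on $E[p]$ then contains $\mathrm{SL}_2(\F_p)$.

Let $D$, $M$ be coprime with $D$ squarefree, and take an Eichler order of level
$M$ in the quaternion algebra of discriminant $D$. Call $D$ definite or indefinite
according as the algebra is. If $D$ is definite, let $Y(D,M)$ be the finite set of
ideal classes and $H(D,M)=\Z_p[Y(D,M)]$, with its usual diagonal pairing. The
weights $(y,y)$ divide $12$, so the pairing is perfect. If $D$ is indefinite, let
$Y(D,M)$ be the complete Shimura curve, $J=J(D,M)$ its Jacobian, and
$H(D,M)=T_pJ$, with the Weil pairing.

For each prime $q$ there is a Hecke operator $T_q$ acting on divisors. It denotes
$U_q$ if $q\mid M$, and translation by a uniformizer of the local division algebra
if $q\mid D$. In the latter case it acts on the part belonging to a newform $g$ by
$a_q(g)$.

Let $\gm$ be the ideal generated by $p$ and the $T_q-a_q(E)$ with $q\nmid DMNp$. It
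is not Eisenstein. So after localizing at $\gm$ we may treat any divisor as having
degree zero, by applying an invertible operator $T_q-q-1$ and then its inverse.
The algebra $\mathbb T$ generated by these $T_q$ on $H(D,M)_\gm$ is reduced. By
\cite{Car} it carries a representation $G_\Q\to\mathrm{GL}_2(\mathbb T)$, whose
reductions are determined by their traces. For indefinite $D$, the group algebra
$\mathbb T[G_\Q]$ acts on $H(D,M)_\gm$ through its quotient $M_2(\mathbb T)$.

We use the following standard facts. For (G1) see \cite{SGA7}, and for (G2) and
(G3) see \cite{Rib90,Buz,BC,Helm} and \cite[\S1]{Nek12}. All identifications
commute with the Hecke operators and respect the pairings.

\begin{itemize}
\item[(G1)] Let $D$ be indefinite and let $\ell$ exactly divide $DM$. Then $J$ is
semistable at $\ell$, with torus split over $\Q_{\ell^2}$. Let $\cX$ be the first
homology over $\Z_p$ of the dual graph, and $\cX^*$ its linear dual. There are a
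saturated submodule $\cX^*(1)\subset T_pJ$ and a surjection $\pi:T_pJ\to\cX$, dual
under the Weil pairing. Frobenius acts on $\cX$ and $\cX^*$ by $T_\ell$. The
cokernel of the monodromy map $\nu:\cX\to\cX^*$ is the $p$-part of the component
group. All this is functorial in the abelian variety.

For an abelian variety with split toric reduction, the Tate module is an
extension of $\cX$ by $\cX^*(1)$ whose class is the period pairing, of valuation
$\nu$. The Kummer class of a point lifts to $H^1(\cX^*(1))$, and the valuation of
the lift represents the component of the point.

\item[(G2)] Let $D$ be indefinite and $\ell\nmid DM$. The supersingular points of
$Y(D,M)$ modulo $\ell$ are defined over $\F_{\ell^2}$ and form the set $Y(D\ell,M)$,
with Frobenius acting by $T_\ell$. They are also the singular points of
$Y(D,M\ell)$ modulo $\ell$, and for that curve $\cX$ is the degree zero part of
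$H(D\ell,M)$.

\item[(G3)] Let $D$ be definite and $\ell\nmid DM$. Then $Y(D\ell,M)$ is a Mumford
curve over $\Q_{\ell^2}$. Its dual graph has edges $Y(D,M\ell)$ and vertices
$Y(D,M)\times\{0,1\}$, the endpoints being given by the two degeneracy maps. The
involution $T_\ell$ of the curve exchanges $(y,0)$ and $(y,1)$. The $p$-part of the
component group is the group of degree zero $\Z_p$-divisors on the vertices
modulo the elements $(\ell+1)(y,i)-(T_\ell y,1-i)$.

\item[(G4)] (Ihara's lemma.) Suppose $p\nmid D$, and $p\nmid M$ unless $p\mid N$. For
$\ell\nmid DMp$, the degeneracy maps give a surjection
$H(D,M\ell)_\gm\to H(D,M)^2_\gm$. For indefinite $D$, the supersingular points
generate $(J(\F_{\ell^2})\otimes\Z_p)_\gm$.
\end{itemize}
The first claim of (G4) follows from strong approximation if $D$ is definite.
Otherwise it is in \cite{Rib84} for $D=1$, in \cite{DT} for $p\nmid M$, and in
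\cite{MS} when the residual image contains $\mathrm{SL}_2(\F_p)$. The second claim
follows from the first by Ribet's argument, which does not depend on the level
away from $\ell$; see \cite[\S9]{BD05} and \cite[\S4]{LT}.

Suppose now that $p\nmid D$ and $p^2\nmid M$, that the primes of $D$ are inert in $K$,
and that the primes of $M$ other than $p$ split. A \emph{CM tower} consists of an
embedding of $K$ in the quaternion algebra, an idele of the algebra away from $p$
for which the embedding of $\co_K$ is optimal, and a half-line $v_0,v_1,\dots$ in
the Bruhat--Tits tree at $p$, with $v_m$ of conductor $p^m$. It determines points
$x_m\in Y(D,M)$ whose $p$-component is $v_m$ if $p\nmid M$, and the oriented edge
$(v_{m-1},v_m)$ if $p\mid M$. Here $U_p$ takes an edge to the sum of its $p$
continuations. The translates $ax_m$, for $a\in\Pic(\Z+p^m\co_K)$, are defined. On
a Shimura curve they are the Galois conjugates of $x_m$, which is rational over
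the ring class field $K[p^m]$.

\begin{itemize}
\item[(G5)] Let $\ell\nmid DMp$ be inert in $K$. To a CM tower on $Y(D,M)$ there
corresponds one on $Y(D\ell,M)$ such that the points $ax_m$ on the curve reduce
modulo $\ell$ to the points $ax_m$ of the finite set. In (G2) the latter are
regarded as supersingular points, and in (G3) as components on one fixed side of
the graph. See \cite[\S\S8--9]{BD05}, \cite{Mol,Nek12}.
\end{itemize}

\subsection{Construction of the Euler system}\label{construction}

Let $DM=Ns$, where $s$ is squarefree and prime to $Np$, and each $\ell\mid s$ comes
with a sign $b_\ell$. A \emph{primitive form modulo $p^j$} on $Y(D,M)$ is a
surjection $\phi:H(D,M)\to\Z/p^j$ if $D$ is definite, or a $G_\Q$-equivariant
surjection $\phi:H(D,M)\to E[p^j]$ if $D$ is indefinite, such that
$\phi T_q=a_q(E)\phi$ for $q\nmid s$ and $\phi T_\ell=b_\ell\phi$ for $\ell\mid s$.

Given a CM tower, put $z_m=\alpha^{-m}(x_m-\alpha^{-1}x_{m-1})$ if $p\nmid N$, and
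$z_m=\alpha^{-m}x_m$ if $p\mid N$. These become norm compatible after applying
$\phi$. In the definite case set
$$\lambda(\phi)=\lim_m\sum_a\phi(az_m)[a]^{-1}\in\Lambda/p^j.$$
In the indefinite case, the images under $\phi$ of the Kummer classes of the $z_m$,
corestricted to the layers of $D_\infty$, define $\kappa(\phi)\in H^1(K,\bT/p^j)$.

Let $g$ be a newform of level $DM$ with coefficients in $\Z_p$, whose Galois lattice
$T_g$ reduces to $E[p]$. There is similarly a surjection $\phi_g$ from $H(D,M)$ onto
$\Z_p$ or $T_g$ with the eigenvalues of $g$, unique up to a unit, and the same
formulas define $\lambda(\phi_g)$ or $\kappa(\phi_g)$. Taking $g=f$ and
$(D,M)=(N^-,N^+)$ defines the elements $\lambda^\infty$ and $\kappa^\infty$ of the
introduction.

The next argument is that of \cite{BD05}. As in \cite{Nek12}, Morita equivalence
takes the place of multiplicity one.

\begin{Prop}\label{raising}
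Let $\phi$ be a primitive form modulo $p^j$ on $Y(D,N^+)$. Let $\ell\nmid DNp$ satisfy
$\ell\not\equiv1\pmod p$ and $a_\ell(E)\equiv b_\ell(\ell+1)\pmod{p^j}$. Then there is
a primitive form $\phi'$ modulo $p^j$ on $Y(D\ell,N^+)$. If $D=N^-n$ and $n\ell$ is a
$j$-chain, the elements attached to $\phi$ and $\phi'$, for corresponding CM towers,
satisfy the reciprocity law of Definition \ref{es}.
\end{Prop}

\begin{proof}
Write $b=b_\ell$. A Frobenius element $\Fr$ at $\ell$ has eigenvalues $b$ and $b\ell$
on $E[p^j]$, and these are distinct modulo $p$.

If $D$ is indefinite, let $\phi'$ be the composite
$$
H(D\ell,N^+)\to(J(\F_{\ell^2})\otimes\Z_p)_\gm=(T_pJ)_\gm/(\Fr^2-1)
\xrightarrow{\ \phi\ }E[p^j]/(\Fr-b)\cong\Z/p^j.
$$
It is surjective by (G4), and has the right eigenvalues by (G2). For admissible
$\ell$ its target is $H^1_\unr(K_\ell,E[p^j])$. As $\ell$ splits completely in
$K[p^m]/K$, the reciprocity law follows from (G5).

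If $D$ is definite, put $J=J(D\ell,N^+)$. By (G3), the function
$(y,i)\mapsto b^i\phi(y)$ defines a surjection $\psi$ from the component group onto
$\Z/p^j$. It is killed by the ideal $I$ generated by $p^j$ and the relations
required of $\phi'$. The quotient $T_pJ/I$ is a module over $M_2(\Z/p^j)$, so has
the form $M_0\otimes E[p^j]$. After localizing at the maximal ideal containing $I$,
the action of $\Fr$ splits the sequence $0\to\cX^*(1)\to T_pJ\to\cX\to0$ as Hecke
modules. So the $b\ell$-eigenspace of $T_pJ/I$ is $\cX^*(1)/I$, and
$M_0\cong\cX^*/I$. View $\psi$ as a surjection $M_0\to\Z/p^j$ and put
$\phi'=\psi\otimes1$.

For admissible $\ell$, (G1) shows that $\phi'$ takes the Kummer class of a point of
$J(K_\ell)$ into $H^1_\ord=H^1(K_\ell,\mu_{p^j})\cong\Z/p^j$, and that the result is
$\psi$ of the component of the point. The reciprocity law again follows from (G5).
\end{proof}

Start from $\phi_f$ and apply the proposition one prime at a time. This gives a
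primitive form $\phi_{n,j}$ and a CM tower on $Y(N^-n,N^+)$ for every $j$-chain $n$.

\begin{Prop}\label{exists}
The elements $\lambda(\phi_{n,j})$ and $\kappa(\phi_{n,j})$ form an Euler system. In
case {\rm (S)}, every $\lambda(\phi_{n,j})$ is divisible by $\omega$.
\end{Prop}

\begin{proof}
The classes are unramified outside $Npn$, and are ordinary at $n$ by (G1). At $p$,
use the Raynaud uniformization $G\to J$, with $G=J$ if $p\nmid N$. After an
unramified quadratic extension, Kummer classes come from $T_pG$. The abelian part
of $G$ is ordinary at $\gm$. So $(T_pG)_\gm$ has a submodule on which inertia acts by
the cyclotomic character, with unramified quotient, and Kummer classes become
unramified in that quotient. The submodule maps to zero in $T^-/p^j$. The image of
$\kappa(\phi_{n,j})$ in $H^1(K_v,\bT^-/p^j)$ is thus a norm compatible family of
unramified classes in an infinitely ramified tower, and is zero.

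Now suppose $p\mid N$ and let $\phi$ be a primitive form on a definite $Y(D,M)$,
viewed as a function of oriented edges $\mathsf e$ of the tree. Let $\psi(v)$ be the
sum of $\phi$ over the edges leaving $v$. At the end of $\mathsf e$ its value is
$\alpha\phi(\mathsf e)+\phi(\bar{\mathsf e})$. As $\alpha^2=1$, the values of $\psi$ at
adjacent vertices differ by the factor $\alpha$. By strong approximation $\psi$ is
Eisenstein, hence zero. Thus
\begin{equation}\label{harmonic}
\psi=0,\qquad\phi(\bar{\mathsf e})=-\alpha\phi(\mathsf e).
\end{equation}
Suppose $p=\mathfrak p\bar{\mathfrak p}$ splits. The edges leaving $v_0$ are $p-1$
translates of $x_1$, an edge $x_0$ of conductor one, and the reverse of
$\mathfrak px_0$. With $u=\#\co_K^\times/2$, we get
\begin{equation}\label{trace}
u\sum_{a\in\Gal(K[p]/K[1])}\phi(ax_1)=\alpha\phi(\mathfrak px_0)-\phi(x_0),
\end{equation}
and likewise for all translates. As $\mathfrak p$ splits completely in
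$D_t\subset K[1]$, the last claim follows.
\end{proof}

\subsection{Lifting to characteristic zero}

Call a prime $r\nmid Np$ \emph{$j$-auxiliary} if it splits in $K$ and its Frobenius
on $E[p^j]$ is conjugate to complex conjugation. Then $r\equiv-1$ and
$a_r(E)\equiv0$ modulo $p^j$. We give it the sign $b_r=-1$. This choice will ensure
that such primes change neither the Selmer groups nor, up to units, the special
elements.

\begin{Prop}\label{lift}
Let $\gn$ be any chain. There is a constant $c$ with the following property. For
almost all $j$ there are a product $r_j$ of distinct $j$-auxiliary primes and a
newform $g$ of level $Nn_jr_j$ with coefficients in $\Z_p$ such that, with $k=j-c$,
\begin{enumerate}
\item $T_g/p^k\cong E[p^k]$, $a_q(g)=a_q(E)$ for $q\mid N$, and $a_\ell(g)=b_\ell$ for
$\ell\mid n_jr_j$;
\item the element $\lambda(\phi_g)$ or $\kappa(\phi_g)$, formed on $Y(N^-n_j,N^+r_j)$,
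is congruent modulo $p^k$ to a unit of $\Lambda$ times $\lambda(\phi_{n_j,j})$ or
$\kappa(\phi_{n_j,j})$.
\end{enumerate}
\end{Prop}

We need three lemmas. The first is Ramakrishna's method \cite{Ram}, in the
relative form of \cite{FKP,Swe}. Let $A=\mathrm{ad}^0T$. Let $\gs$ be obtained by
appending to $\gn$ finitely many sequences of $j$-auxiliary primes, and define
$H^1_\gs(\Q,A)$ as in \S\ref{patching}. For $\ell\mid s_j$, let $A_\ell\subset A/p^j$ be
the line of nilpotent endomorphisms with image in the $b_\ell\ell$-eigenline of
Frobenius. It is a direct summand isomorphic to $\mu_{p^j}$. Let $B_p\subset A$ be
the stabilizer of $T^+$, and $A_p\subset B_p$ its nilpotent line. Let $\Sel_\gs(A)$
consist of the classes which come from $H^1(\Q_\ell,A_\ell)$ at each member of $\gs$,
and which at $p$ come from a class in $H^1(\Q_p,B_p)$ whose image in
$H^1(\Q_p,B_p/A_p)$ is unramified.

\begin{Lem}\label{kill}
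We can choose $\gs$ so that $\Sel_\gs(A)=0$.
\end{Lem}

\begin{proof}
The modules $A/p$ and $A(1)/p$ have no $G_\Q$-invariants, so $H^1_\gs(\Q,A)$ and
$H^1_\gs(\Q,A(1))$ are torsion free. Suppose $0\ne c\in\Sel_\gs(A)$. It suffices to
enlarge $\gs$ so that the rank drops.

Compare the rank of each local condition with that of the local $H^0$. The
difference is $-1$ at infinity and $0$ at the members of $\gs$. It is $0$ at
$q\mid N'$, since $H^0(\Q_q,A(1))=0$. At $p$ it is $1$. Indeed, for good $p$ the
groups $H^0,H^1,H^2$ of $A_p$ have ranks $0,1,0$, and the claim follows from the
long exact sequence. For $p\mid N$ we have $H^0(\Q_p,A)=0$, the unramified class of
$B_p/A_p$ does not lift because $\ord(\bq)\neq0$, and what remains is
$H^1(\Q_p,\Z_p(1))/\bq$. The Greenberg--Wiles formula modulo $p^m$, for growing
$m$, now shows that the dual Selmer group of $A(1)\otimes\Q_p/\Z_p$ is infinite.
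Its Tate module supplies a class $0\ne c^*\in H^1_\gs(\Q,A(1))$ orthogonal to all
the local conditions.

Write $A=A_1\oplus A_2$ as follows. Without complex multiplication, $A_1=0$.
Otherwise $A_1$ and $A_2$ are the diagonal and antidiagonal matrices with respect
to the two eigenlines of $T$. In both cases $A_2\otimes\Q_p$ is irreducible. The
component of $c$ in $A_2$ is nonzero. Otherwise the local conditions would make
$c$ an everywhere unramified class in $H^1(\Q,A_1)$, and it would vanish by the
finiteness of the class group of the field of complex multiplication.

Evaluating cocycles on sequences $h=(h_j)$ in $G_F$ turns $c$ and $c^*$ into
$G_\Q$-equivariant homomorphisms from $\prod_jG_F$ to $A$ and $A(1)$. A class whose
homomorphism is zero is inflated from $\Gal(F/\Q)$. The Lie algebra of this group
is reductive, and acts semisimply and without invariants on $A_2\otimes\Q_p$ and
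$A(1)\otimes\Q_p$. So these modules have no cohomology over $\Gal(F/\Q)$. Hence the
values of $c^*$ span a nonzero subrepresentation, and the $A_2$-components of the
values of $c$ span $A_2\otimes\Q_p$.

Take $\sigma\in G_K$ of pro-order prime to $p$ acting on $T$ as complex conjugation.
Let $A_\sigma$ be the nilpotent line with image $T^{\sigma=1}$. In the CM case
$\sigma$ exchanges the two eigenlines. So in all cases the line $A^{\sigma=1}$ lies
in $A_2$, and $A_\sigma$ generates $A\otimes\Q_p$ as a representation. A group is not
the union of two proper subgroups. We can therefore find $h$ such that $c(h)$ is
nonzero in $A/(\sigma-1)A$ and $c^*(h)$ is not orthogonal to $A_\sigma$.

Choose new primes $\gr=(\ell_j)$ with Frobenius $h_j\sigma$ in a finite Galois
extension which contains $K(E[p^j])$ and splits all classes of $A/p^m$ and
$A(1)/p^m$, for $m\le j$, unramified outside $Nps_j$. Then $\ell_j$ is $j$-auxiliary,
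$\loc_\gr c\ne0$, and $\loc_\gr c^*$ pairs nontrivially with the new local
condition, which is free of rank one. By global reciprocity against $c^*$, every
class in $\Sel_{\gs\gr}(A)$ vanishes at $\gr$. So $\Sel_{\gs\gr}(A)$ is contained in
the kernel of $\loc_\gr$ on $\Sel_\gs(A)$, which has smaller rank.
\end{proof}

\begin{Lem}\label{hensel}
Let $R$ be a finite flat $\Z_p$-algebra and $\varphi:R\to\Z/p^j$ a homomorphism.
Suppose that $\Omega_{R/\Z_p}\otimes_\varphi\Z/p^j$ has length $c<j/2$. Then
$\varphi$ modulo $p^{j-c}$ lifts to a homomorphism $R\to\Z_p$.
\end{Lem}

\begin{proof}
Write $R=\Z_p[x_1,\dots,x_d]/I$ with $\varphi(x_i)=0$. There are $u_1,\dots,u_d\in I$
whose Jacobian determinant at $0$ has valuation $c$. By Hensel's lemma they have a
common zero $a\equiv0\pmod{p^{j-c}}$. Write $u_i=\sum_k u_{ik}(x_k-a_k)$ and
$\Delta=\det(u_{ik})$. Then $\Delta(a)$ and $\Delta(0)$ have valuation $c$, so
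$\Delta\neq0$ in $R$. By Cramer's rule $\Delta$ kills each $x_k-a_k$ in $R$. Hence
$w(a)\Delta=0$ in $R$ for every $w\in I$, and flatness gives $w(a)=0$.
\end{proof}

The last lemma bounds the failure of multiplicity one, in the spirit of
\cite{Helm,Swe}. Let $g$ be a newform of level $N_g$, with $p^2\nmid N_g$,
coefficients in $\Z_p$, and $T_g/p\cong E[p]$. For $D$ a product of primes exactly
dividing $N_g$, put $H(D)=H(D,N_g/D)$. Let $I_g$ be generated by all $T_q-a_q(g)$.

\begin{Lem}\label{mult}
If $p\nmid D$, the torsion of $H(D)/I_g$ is killed by $\prod_{q\mid D}(q^2-1)$.
\end{Lem}

\begin{proof}
Write $H(D)/I_g$ as $M_D$ or $M_D\otimes T_g$ according as $D$ is definite or
indefinite. Then $M_D$ has rank one. For $D=1$ it is free by
\cite[Theorem 2.1]{Wil}, since $E[p]$ is ordinary and $p$-distinguished. We pass
from $D$ to $Dq$. Let $\Fr$ be a Frobenius element at $q$. Then $(\Fr^2-1)T_g$ lies
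in a line of $T_g$, and contains $q^2-1$ times that line.

If $D$ is indefinite, (G1) and (G2) make $M_{Dq}$ a quotient of
$M_D\otimes T_g/(\Fr^2-1)$. If $D$ is definite, (G3) gives a map $H(D)\to H(Dq)$
with image $\cX^*(1)\supset(\Fr^2-1)H(Dq)$. So a quotient of $M_D$ contains a copy of
$(q^2-1)M_{Dq}$. A surjection between modules of rank one is surjective on
torsion, and the claim follows in both cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Take $\gs=(n_jr_j)$ as in Lemma \ref{kill}. By Proposition \ref{raising} there is a
primitive form modulo $p^j$ on $Y(N^-s_j,N^+)$. Let $R_j$ be the quotient of
$\mathbb T$ acting on the summand of $H(N^-s_j,N^+)_\gm$ where $T_\ell=b_\ell$ for all
$\ell\mid s_j$. The primitive form gives $\varphi_j:R_j\to\Z/p^j$. Put
$\Omega_j=\Omega_{R_j/\Z_p}\otimes\Z/p^j$.

The ring $R_j$ is reduced and finite flat, and is generated by the traces of its
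representation $\rho_j$. At $\ell\mid s_j$, the representation $\rho_j$ is an
extension of $1$ by the cyclotomic character, twisted by the unramified character
of sign $b_\ell$. At $p$ it has an unramified quotient of rank one. Indeed, this is
so at each point of characteristic zero, and the relevant line is an eigenline of
an element with residually distinct eigenvalues. So differentiating $\rho_j$ embeds
$\Hom(\Omega_j,\Z/p^m)$, for $m\le j$, in the group of classes of
$H^1(G_{\Q,Nps_j},A/p^m)$ satisfying the local conditions above.

In particular $\Omega_j$ has a bounded number of generators. If its exponent tended
to infinity along the ultrafilter, surjections $\Omega_j\to\Z/p^{m_j}$ with
$m_j\to\infty$ would patch to a class in $\Sel_\gs(A)$ that is nonzero modulo $p$.
So $\Omega_j$ has bounded length for almost all $j$. Lemma \ref{hensel} now gives a
newform $g$ with $T_g/p^k\cong E[p^k]$, whose level divides $Ns_j$ and is divisible
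by $N^-s_j$, and with $a_\ell(g)=b_\ell$ for $\ell\mid s_j$.

Let $k$ be large. At $q\mid N'$, the lattices $T_g$ and $T$ have the same Swan
conductor, and $\mathrm{rank}\,T_g^{I_q}\le\mathrm{rank}\,T^{I_q}$. If $p\mid N$, then
$E[p^k]$ is not finite flat at $p$. So the level is exactly $Ns_j$. If $q^2\mid N$
then $a_q(g)=0=a_q(E)$. For the other $q\mid N$, the sign $a_q$ is read off from the
trace $a_q(1+q)$ of a Frobenius element, or from the unramified quotient if $q=p$.
This proves (a).

For each prime $r\mid r_j$ in turn, compose $\phi_{n_j,j}$ with the sum
$\pi_1+\pi_2$ of the two degeneracy maps at $r$. By (G4) the result is again
surjective. As $\pi_1U_r=r\pi_2$ and $\pi_2U_r=T_r\pi_2-\pi_1$, it has
$U_r$-eigenvalue $-1$. Lift the CM tower by choosing at $r$ an edge of conductor
one. The two images of the new $x_m$ are the old $x_m$ and its translate by a prime
above $r$. So $\lambda$ or $\kappa$ is multiplied by $1+\sigma$ for some
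$\sigma\in\Gamma$, which is a unit.

We arrive at a primitive form on $Y(N^-n_j,N^+r_j)$ which is killed by $I_g$ modulo
$p^k$. By Lemma \ref{mult}, the torsion of $M_{N^-n_j}$ is killed by
$\prod_{q\mid N^-}(q^2-1)$, a number independent of $j$. After $c$ is enlarged, this
form is therefore a unit multiple of $\phi_g$ modulo $p^k$. This proves (b).
\end{proof}

\begin{Prop}\label{mu}
The special element is not divisible by $p$ in $\Lambda$, respectively in
$H^1(K,\bT)$. In particular it is nonzero.
\end{Prop}

\begin{proof}
For an ordinary newform $g$ in the definite case, with absolutely irreducible
residual representation, $\lambda(\phi_g)$ is nonzero modulo $p$. This is Vatsal's
theorem in the form \cite[Theorem C]{CH}, which allows $p$ to divide the level. It
settles the case $\epsilon(N^-)=-1$. Otherwise apply Proposition \ref{lift} to an
ultraprime $\gl$. For some $j$ the element $\lambda(\phi_{\ell_j,j})$ is then nonzero
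modulo $p$, and it is a localization of $\kappa^\infty$.
\end{proof}

\subsection{Special values}

Let $g$ be as in Proposition \ref{lift}, of level $N_g=Nnr$ with $n>1$. For $q$
exactly dividing $N_g$, the lattice $T_g$ is an extension of $\Z_p$ by $\Z_p(1)$ over
$\Q_{q^2}$. Let $c_q(g)\in\Z_p$ be the valuation of its class, which is nonzero and
well defined up to a unit. For $q=p$ call the class $\bq_g$.

Let $\eta(D)$ generate the values of the pairing on the sublattice of $H(D)$ where
$T_q=a_q(g)$ for all $q\nmid N_g$. The following formula is of Ribet--Takahashi type
\cite{RT,PW}. That one well behaved prime can serve for all the others goes back
to \cite{RT,Tak}; see also \cite{Ham}.

\begin{Lem}\label{RT}
For every product $D$ of primes exactly dividing $N_g$,
$$\eta(1)\sim\eta(D)\prod_{q\mid D}c_q(g).$$
\end{Lem}

\begin{proof}
Call the right side $\eta^*(D)$. Let $D$ be indefinite, let $q$ exactly divide $N_g$,
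and apply (G1) at $q$. The sublattice in question is isomorphic to $T_g$, by
irreducibility. Choose a basis $e_1,e_2$ with $e_1\in\cX^*(1)$. By functoriality,
$\nu\pi e_2\sim c_q(g)e_1$. Write $\pi e_2=ax$ with $x\in\cX$ primitive. Then
$$c_q(g)\,\eta(D)\sim a^2(x,x).$$

If $q\nmid D$, then $(x,x)\sim\eta(Dq)$ by (G2). Also $\nu x$ is primitive, because a
non-Eisenstein form is not constant modulo $p$. So $a\sim c_q(g)$, and
$\eta^*(D)\sim\eta^*(Dq)$.

Fix a prime $\ell\mid n$. If $q=\ell$ divides $D$, then $(x,x)\sim\eta(D/\ell)$ by
(G3). As $\ell^2\not\equiv1$, the action of $\Fr^2$ splits $\pi$ as a map of Hecke
modules, so $a$ is a unit. Thus $\eta^*(D)\sim\eta^*(D/\ell)$.

We have shown that $\ell$ may be added to or removed from any $D$ without changing
$\eta^*$, and that any prime may be added to an indefinite $D$. These moves connect
every $D$ to $1$.
\end{proof}

Write $2\pi i\,g\,dz=\Omega^+\xi^++\Omega^-\xi^-$, where $\xi^\pm$ are $p$-adically
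primitive eigenclasses in the Betti cohomology of $X_0(N_g)$, and put
$$L^\alg(g)=\sqrt{d_K}\,L(g/K,1)/\Omega^+\Omega^-.$$
Assume that $n$ is definite in cases (N) and (S), and indefinite in case (I).
Define $\theta(g)$ by (\ref{theta}), using $\lambda(\phi_g)$ or $\kappa(\phi_g)$, and
$\bq_g$. We take $j$ large. Then $\bq_g$ is close to a unit multiple of $\bq$, so
$\rec_v(\bq_g)\ne0$ in case (S). With $\alpha_g$ the unit root of $g$, put
$$
\mathcal M=(1-\alpha_g^{-1})^2(1-\epsilon(p)\alpha_g^{-1})^2\ \text{ in case (N)},
\qquad\mathcal M=c_p(g)^{-e}\ \text{ otherwise.}
$$

\begin{Prop}\label{special}
We have $\theta(g)^2\prod_{q\mid N^-n}c_q(g)\sim\mathcal M\,L^\alg(g)$.
\end{Prop}

\begin{proof}
Let $D$ be $N^-np$ in case (I), and $N^-n$ otherwise. It is definite. Put
$\Pi=\sum_{a\in\Pic(\co_K)}\phi_g(ax_0)$, where $x_0$ is a Gross point of conductor
one on $Y(D,N_g/D)$. Gross's formula \cite[Theorem 1.2]{CST} reads
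$$L(g/K,1)\sim\frac{8\pi^2(g,g)}{u^2\sqrt{|d_K|}}\cdot\frac{\Pi^2}{\eta(D)}.$$
Integrating $g\,dz$ against its complex conjugate gives
$8\pi^2i(g,g)\sim\eta(1)\Omega^+\Omega^-$. By Lemma \ref{RT},
$L^\alg(g)\sim\Pi^2\prod_{q\mid D}c_q(g)$. It remains to show that
$$\theta(g)^2\sim\mathcal M\Pi^2\ \text{ in cases (N) and (S)},\qquad
\theta(g)\sim\Pi\ \text{ in case (I)}.$$
For elliptic curves, cases (S) and (I) are the formulas of Bertolini and Darmon
\cite{BD99,BD97}. We give the arguments for $g$.

\emph{Case {\rm (N)}.} Let $p\nmid N$. The neighbors of $v_0$ are $1+\epsilon(p)$
translates of $v_0$ and $p-\epsilon(p)$ translates of $v_1$. Hence
\begin{align*}
u\,\theta(g)&=\alpha_g^{-1}\big(a_p(g)-1-\epsilon(p)-\alpha_g^{-1}(p-\epsilon(p))\big)\Pi\\
&=(1-\alpha_g^{-1})(1-\epsilon(p)\alpha_g^{-1})\Pi.
\end{align*}
If $p\mid N$, then (\ref{trace}) gives $u\,\theta(g)=2\Pi$, and $\mathcal M$ is a unit.

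\emph{Case {\rm (S)}.} Choose the coordinate $x$ on $\mathbf P^1(\Q_p)$ so that
$K_v^\times=\Q_p^\times$ acts by multiplication and the half-line $(v_m)$ ends at $1$.
Let $\varpi$ generate the least principal power of $v$, and put
$\xi=\varpi/\bar\varpi$. Let $a$ run through prime-to-$p$ ideles representing
$\Pic(\co_K)/\langle v\rangle$. By (\ref{harmonic}), $\phi_g$ defines for each $a$ a
$\xi$-invariant measure $\mu_a$ on $\mathbf P^1(\Q_p)$ of total mass zero. The
fundamental domain $\mathcal F=\Z_p\smallsetminus\xi\Z_p$ also has mass zero. So
$$u\,\lambda(\phi_g)'(\one)=\pm\sum_a\int_{\mathcal F}\rec_v(x)\,d\mu_a(x).$$

Let $Q_a$ be the multiplicative integral of $(x-\xi z)/(x-z)$ against $\mu_a$, for
$z$ in the $p$-adic upper half plane. Its valuation is, up to sign, the sum of
$\phi_g$ along the path from $v_0$ to $\xi v_0$, whence $\sum_a\ord(Q_a)=\pm\Pi$. These
integrals give the period pairing of the Mumford curve $Y(Dp,N_g/Dp)$
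\cite[\S2]{Das}. So by (G1), $Q_a$ lies on the $\Q_p$-line spanned by $\bq_g$.

To compute $Q_a$, cut $\mathbf P^1(\Q_p)$ into the sets $\xi^i\mathcal F$ with
$|i|\le m$ and two discs about $0$ and $\infty$. On the discs the integrand tends to
$\xi$ and to $1$. The other pieces contribute the integral over $\mathcal F$ of
$$\prod_{i=-m}^m\frac{\xi^ix-\xi z}{\xi^ix-z}=\xi^m\,\frac{x-\xi^{m+1}z}{\xi^mx-z}.$$
Constants integrate to $1$ over $\mathcal F$. Letting $m\to\infty$, we find that
$Q_a$ is a power of $\xi$ times the multiplicative integral of $x$ over
$\mathcal F$. As $\rec_v(\xi)=0$,
$$u\,\lambda(\phi_g)'(\one)=\pm\sum_a\rec_v(Q_a)=\pm\frac{\rec_v(\bq_g)}{c_p(g)}\,\Pi.$$

\emph{Case {\rm (I)}.} Apply (G1) and (G2) at $p$ to $J=J(N^-n,N^+r)$. The surjection
$T_pJ\to T_g$ factors through the Tate module of the $p$-new quotient of $J$, which
has toric reduction. It induces $\phi^+:\cX^*\to T_g^+(-1)$ and
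$\phi^-:\cX\to T_g^-$, with $\phi^+\nu=c_p(g)\phi^-$. Here $\phi^-$ is surjective, so it
is the form on $Y(D,N_g/D)$ used to define $\Pi$.

The primes of $K[p^m]$ above $p$ are indexed by $\Pic(\co_K)$. Each is totally
ramified over $K_p$, of degree $e_m=(p+1)p^{m-1}/u$. At these primes $x_m$ reduces to
the nodes $ax_0$, for some Gross point $x_0$ of conductor one. Moreover $x_m$
corresponds to the canonical isogeny from a quasi-canonical lifting of level $m$
to one of level $m-1$. So it lies in the annulus over the node at a distance from
one fixed end equal to $1/ue_m$ times the width; see \cite{Gro,BD97}. The width of
the annulus over a node $y$ is $(y,y)$. Hence the image of $x_m$ in the component
group $(\cX^*/e_m\nu\cX)_\gm$ is $\pm u^{-1}\nu(ax_0)$, with sign independent of $a$.

By (G1), any lift of the Kummer class of $z_m$ to the local $H^1$ of $T_g^+$ has
valuation $\pm u^{-1}c_p(g)\phi^-(ax_0)$ modulo $e_m$. Norms in totally ramified
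extensions preserve normalized valuations. Summing over $a$ gives
$$u\,\ord(\kappa(\phi_g))\equiv\pm c_p(g)\Pi\pmod{p^{m-1}}$$
for every $m$, and so $\theta(g)\sim\Pi$.
\end{proof}

\section{Iwasawa theory of elliptic curves}

\subsection{The main conjecture}

Let $\lambda^\infty$ or $\kappa^\infty$ be the special element of
\S\ref{construction}, and let $U$ be the image of $\cS$ in $H^1(D_t,T)$. The proof of
the following theorem occupies the rest of the article.

\begin{Thm}\label{main}
Let $E$ have good ordinary or multiplicative reduction at $p>3$, and let
$(d_K,pN)=1$. Assume Hypothesis \ref{hyp}, and also Hypothesis \ref{ram} if
$p\mid N$.
\begin{enumerate}
\item The special element is nonzero. The modules $\cS$ and $X$ have rank $0$ if
$\epsilon(N^-)=-1$ and rank $1$ if $\epsilon(N^-)=1$, and $X_\tors$ has
$\mu$-invariant zero.
\item If $\epsilon(N^-)=-1$ then, as ideals of $\Lambda$,
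$$
(\lambda^\infty)^2=\ch(X)\cdot\begin{cases}1&\text{in case \rm(N),}\\
\omega^2&\text{in case \rm(S),}\\ \omega&\text{in case \rm(I).}\end{cases}
$$
\item If $\epsilon(N^-)=1$ then, as ideals of $\Lambda$,
$$
\ch(\cS/\Lambda\kappa^\infty)^2=\ch(X_\tors)\cdot\begin{cases}1&\text{in case \rm(N),}\\
\omega^2&\text{in case \rm(S),}\\ \ch(U)&\text{in case \rm(I).}\end{cases}
$$
\end{enumerate}
\end{Thm}

By Propositions \ref{exists} and \ref{mu}, Theorem \ref{rigidity} applies, and in all
three cases $\delta=\omega\delta_0$ with $\delta_0\in\Lambda$. The main point is to
show that $\delta_0$ is a unit.

\subsection{Comparison with the cyclotomic tower}

Let $g$ be $f$ or a form from Proposition \ref{lift}. Let $\mathcal L(g)$ be the
product of the cyclotomic $p$-adic $L$-functions of $g$ and $g\otimes\epsilon$,
normalized by $p$-adically primitive modular symbols. The twist of $\xi^-$ by
$\epsilon$ is primitive: twisting again only removes the Euler factors at $d_K$,
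which preserves primitivity by Ihara's lemma. So the interpolation formula, with
the theorem of Greenberg and Stevens \cite{GS} when $e>0$, gives up to a unit
\begin{equation}\label{interp}
\mathcal L(g)\equiv\mathcal M\,L^\alg(g)\prod_v\rec^{\mathrm{cyc}}_v(\bq_g)\cdot
(\gamma_{\mathrm{cyc}}-1)^e\pmod{(\gamma_{\mathrm{cyc}}-1)^{e+1}}.
\end{equation}
Here $\gamma_{\mathrm{cyc}}$ and $\rec_v^{\mathrm{cyc}}$ refer to the cyclotomic
$\Z_p$-extension of $K$. By \cite{BDGP}, $\rec^{\mathrm{cyc}}_v(\bq)\ne0$, so the same
holds for $\bq_g$ when $j$ is large.

Let $\mathcal G(g)$ be $(\gamma_{\mathrm{cyc}}-1)^e$ times the characteristic ideal of
the analogue of $X$ for $T_g$ over the cyclotomic $\Z_p$-extension of $K$. It is the
product of the characteristic ideals of the duals of Greenberg's Selmer groups of
$g$ and $g\otimes\epsilon$ over $\Q(\mu_{p^\infty})^{\mu_{p-1}}$. We quote three
results.
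\begin{itemize}
\item[(C1)] If $p\nmid N$, the dual Selmer groups are torsion, and $\mathcal G(g)$
divides $\mathcal L(g)$ after inverting $p$ \cite[Theorem 17.4]{Kato}.
\item[(C2)] If $E'/\Q$ is good ordinary at $p>3$ and $E'[p]$ is irreducible, its
$p$-adic $L$-function is $p^{d(E')}$ times a characteristic series of its dual
Selmer group, for some $d(E')\in\Z$ \cite[Theorem 1.1.2(a)]{BCS}.
\item[(C3)] The cyclotomic main conjecture holds integrally for a $p$-ordinary
newform of weight two whose residual representation is irreducible and is
ramified at a prime $q\ne p$ exactly dividing the level, even if $p$ divides the
level \cite[Theorem A]{Ski}.
\end{itemize}
Write $E^y$ for the quadratic twist of $E$ by $y$. Put $d=d(E)+d(E^{d_K})$ if
$p\nmid N$, and $d=0$ if $p\mid N$.

Let $\Sigma$ be the set of primes of $K$ dividing $N'n_jr_j$. Form the Selmer
complex of \S\ref{complexes} for $T_g$ over the cyclotomic tower, with $\Sigma$ in
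place of the primes dividing $N'$ and with no chain. Let $A^\Sigma(g)$ be its
matrix. The sequence (\ref{XZ}) and Lemma \ref{bockstein} hold for it, with the same
proofs. In particular
\begin{equation}\label{detcyc}
\det A^\Sigma(g)\sim\mathcal G(g)\prod_{v\in\Sigma}
\det\big(1-[\Fr_v]^{\pm1}\Fr_v\mid V_g^{I_v}\big).
\end{equation}

\begin{Lem}\label{cyc}
For almost all $j$, the form $g$ of Proposition \ref{lift} satisfies
$\mathcal L(g)\sim p^d\,\mathcal G(g)$.
\end{Lem}

\begin{proof}
If $p\mid N$, apply (C3) to $g$ and $g\otimes\epsilon$. For $p\nmid N$ we follow
Greenberg and Vatsal \cite{GV}, but modulo $p^k$. Put
$$\mathcal R=\prod_{\ell\mid n_jr_j}(1-b_\ell[\Fr_\ell])(1-\epsilon(\ell)b_\ell[\Fr_\ell]).$$
The complexes for $f$ and $g$ agree modulo $p^k$. The factors at $\Sigma$ in
(\ref{detcyc}) are nonzero modulo $p$, so may be cancelled. This gives
$\mathcal G(g)\equiv\mathcal R\,\mathcal G(f)\pmod{p^k}$, up to a unit.

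Stabilize $f$ at each $\ell\mid n_jr_j$, with $U_\ell$-eigenvalue the root of the Hecke
polynomial congruent to $b_\ell$. Its two modular symbols remain primitive by (G4),
and are killed by $I_g$ modulo $p^k$. By Lemma \ref{mult} with $D=1$, they are unit
multiples of those of $g$ modulo $p^k$. Hence also
$\mathcal L(g)\equiv\mathcal R\,\mathcal L(f)\pmod{p^k}$, up to a unit.

Now $\mathcal R$ is nonzero modulo $p$, and $\mathcal L(f)\sim p^d\mathcal G(f)$. Once
$k$ exceeds the $\mu$-invariants of $\mathcal L(f)$ and $\mathcal G(f)$, it follows
that $\mathcal L(g)$ and $p^d\mathcal G(g)$ have the same $\lambda$- and
$\mu$-invariants. By (C1) they differ by a unit.
\end{proof}

\begin{Prop}\label{defect}
We have $\delta_0(\one)^2\sim p^d$. In particular $d\ge0$.
\end{Prop}

\begin{proof}
Take $\gn$ as in Proposition \ref{value} and $g$ as in Proposition \ref{lift}, and
write $n=n_j$, $r=r_j$. Let $\widetilde H^\Sigma$ be the Pontryagin dual of the
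cokernel of $A^\Sigma(g)(\one)$. As in (\ref{H2}), it consists of cocycles in
$W_g=T_g\otimes\Q_p/\Z_p$ with local trivializations. Forgetting those at $nr$ gives
$$0\to\bigoplus_{v\mid nr}H^0(K_v,W_g)\to\widetilde H^\Sigma\to\widetilde H'\to0.$$
For $m\le k$, the group $\widetilde H'[p^m]$ is described like
$\widetilde H(E[p^m])$, except that the condition at $v\mid nr$ is the kernel
$H^0(K_v,W_g)/p^m$ of $H^1(K_v,E[p^m])\to H^1(K_v,W_g)$.

For $v=\ell\mid n$, the group $H^0(K_v,W_g)$ is cyclic of order $\sim c_\ell(g)$, and
$P_v(g)$ is a unit. The kernel contains the image of $H^1(K_v,\Z_p(1))$, so it is
$H^1_\ord$. For $v$ above a prime $\ell\mid r$, Frobenius acts by $-\ell$ on the
divisible unramified line of $W_g$, and by $-1$ on the quotient. So
$H^0(K_v,W_g)$ lies in this line and has order $\sim\ell+1=P_v(g)$, and the kernel
is $H^1_\unr$.

So for each $m$ and almost all $j$, the group $\widetilde H'[p^m]$ is dual to
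$H^2(\overline C_\gn)/p^m$. Also $\widetilde H'$ has corank at least $e$. Taking $m$
large, we see that $\widetilde H'$ is dual to a module isomorphic to
$H^2(\overline C_\gn)$. Hence the cokernel of $A^\Sigma(g)(\one)$ has rank $e$, and the
order of its torsion is
$$h(g)\sim h_\gn\prod_{\ell\mid n}c_\ell(g)\prod_{v\mid nr}P_v(g).$$
On the other hand, Lemmas \ref{bockstein} and \ref{cyc}, with (\ref{interp}) and
(\ref{detcyc}), give
$$p^d\,h(g)\sim\mathcal M\,L^\alg(g)\prod_{v\in\Sigma}P_v(g).$$
For large $j$ we have $P_v(g)=P_v$ for $v\mid N'$, and $c_q(g)\sim c_q$ for $q$ exactly
dividing $N$. Using Proposition \ref{special} and (\ref{P}), we conclude that
$$p^d\,h_\gn\sim\cP(\one)\,\theta(g)^2$$
for almost all $j$. By Proposition \ref{lift}(b), suitable unit multiples of
$\theta(g)$ converge to $\theta_\gn$. In case (I) this uses the injectivity of
$H^1(K_p,\bT^+/p^k)\to H^1(K_p,\bT/p^k)$, which holds because
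$H^0(K_p,\bT^-/p^k)=0$. Thus $p^dh_\gn\sim\cP(\one)\theta_\gn^2$, and Proposition
\ref{value} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first show that $d=0$. This is so by definition if $p\mid N$, so let $p\nmid N$.
For surjective $E[p]$ it follows from \cite[Theorem 1.1.2(b)]{BCS}; the following
argument works in general.

Suppose that every prime dividing $Np$ splits in $K$, and that $d_K$ is odd and not
$-3$. Then \cite[Theorem 1.2.2(a)]{BCS} gives the equality in (c) after inverting
$p$. So $\delta$ is a power of $p$ up to a unit, and by Proposition \ref{mu} it is a
unit. Proposition \ref{defect} shows that $d=0$ for such a pair $(E,K)$.

For general $K$ put $y=d_K$. Choose primes $q_1\equiv-1$ and $q_2\equiv1$ modulo
$8Npy$, with $q_2\equiv y\pmod{q_1}$, and put $z=-q_1$, $w=q_2$. The preceding
paragraph applies to $(E,\Q(\sqrt z))$ and to $(E^y,\Q(\sqrt{zw}))$, so
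$$d(E)+d(E^z)=0,\qquad d(E^y)+d(E^{yzw})=0.$$
The curve $E^z$ has conductor $Nq_1^2$. In $\Q(\sqrt{yw})$ the prime $q_1$ splits, and
the primes dividing $Np$ behave as they do in $K$. So the pair
$(E^z,\Q(\sqrt{yw}))$ satisfies Hypothesis \ref{hyp}, and Proposition \ref{defect}
gives
$$d(E^z)+d(E^{yzw})\ge0.$$
Therefore $d=d(E)+d(E^y)\le0$. As also $d\ge0$, we have $d=0$.

By Proposition \ref{defect}, $\delta_0$ is a unit. Theorem \ref{rigidity} for the
empty chain now reads
\begin{equation}\label{final}
(\cI')^2\sim\omega^2\,\ch(X'_\tors).
\end{equation}
Together with Propositions \ref{edge}(a) and \ref{mu}, Lemma \ref{dual}(a) and
(\ref{prime}), this proves (a). In cases (N) and (S) we have $\cS'=\cS$ and $X'=X$,
so (b) and (c) follow.

In case (I) put $\omega_1=\ch(\cS'/\cS)$. By (\ref{prime}),
$$\cI'\sim\omega_1\cI,\qquad\ch(X_\tors)\sim(\omega/\omega_1)\,\ch(X'_\tors),$$
and (\ref{final}) becomes $\cI^2\sim(\omega/\omega_1)\,\ch(X_\tors)$. In the definite
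case $\cS'=0$ and $\omega_1=1$. In the indefinite case, $\cS'$ is saturated in
$H^1(G_{K,Np},\bT)$, so the kernel of $\cS\to H^1(D_t,T)$ is $\omega\cS'$. Thus
$U\cong\cS/\omega\cS'$ has characteristic ideal $\omega/\omega_1$. This proves the
theorem. \qed

\end{document}
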